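\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Remark}[equation]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\newcommand{\CC}{\mathbb C}
\newcommand{\WW}{\mathbb W}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
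\newcommand{\bx}{\mathbf x}
\newcommand{\ft}{\mathfrak t}

\begin{document}

\title{Endo-parameters and wild inertia\\ for $p$-adic classical groups, $p$ odd}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the wild local Langlands conjecture of Kurinczuk, Skodlerack and Stevens for unitary, symplectic and orthogonal groups over a finite extension of $\mathbb Q_p$, $p$ odd. Two irreducible representations have the same endo-parameter if and only if their extended Langlands parameters have the same restriction to wild inertia.
\end{abstract}

\section*{Introduction}

C.~J.~Bushnell and P.~C.~Kutzko built the supercuspidal representations of a $p$-adic general linear group out of simple characters \cite{BK}. The ramification theorem of Bushnell and G.~Henniart gives these characters a Galois meaning: to know the endo-class of the simple character is to know the restriction of the Langlands parameter to wild inertia \cite{BH2}.
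For a classical group in odd residual characteristic, the corresponding objects are the semisimple characters of S.~Stevens \cite{S2,S3}. R.~Kurinczuk, D.~Skodlerack and Stevens classified their intertwining classes by {\it endo-parameters} \cite{KSS}. An endo-parameter has two layers, a formal sum of endo-classes and a family of Witt types. The Langlands correspondence also has two layers, a parameter $\varphi$ and a character $\chi$ of a component group. The {\it wild local Langlands conjecture}, stated in the introduction of \cite{KSS}, predicts that the correspondence induces a bijection between endo-parameters and restrictions of the pairs $(\varphi,\chi)$ to wild inertia.

There are two reasons to want such a statement. First, D.~Helm, Kurinczuk, Skodlerack and Stevens have shown that endo-parameters index the blocks of smooth representations over $\overline{\mathbb Z}[1/p]$ \cite{HKSS}, so the conjecture describes these blocks in Galois terms. Second, it says which members of an $L$-packet are built from the same semisimple character. It does so even for wildly ramified parameters, for which no explicit correspondence is known.

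We prove the conjecture for every odd $p$, over fields of characteristic zero (theorem \ref{main}), and we compute the restriction of $\varphi$ to wild inertia from any semisimple character in the representation (theorem \ref{ramification}). For $\SO(2n)$ everything is taken up to conjugation by $\Or(2n)$, as in the endoscopic classification. We use that classification and its standard consequences as they stand in the literature. We do not obtain a closed formula for $\chi$ in terms of Witt types.\\
The closest earlier result is due to C.~Blondel, Henniart and Stevens \cite{BHS}. They treat the first layer for symplectic groups, and we use their theorem. To our knowledge the conjecture itself was open for each family of classical groups. For large $p$, R.~Ganapathy and S.~Varma \cite{GV} and M.~Oi \cite{Oi} compared the depths of a representation and of its parameter; we obtain equality for all odd $p$ (corollary \ref{depth}). The recent work of J.-F.~Dat and J.~Fintzen on blocks \cite{DF}, and that of S.~Cotner and T.~Feng on parameters \cite{CF}, concern general reductive groups within the tame setting of Yu's construction.

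Our starting point is the method of L.~Blasco and Blondel for $\mathrm G_2$ \cite{BB}, which extends that of Stevens \cite{S1}. They obtain characters of a fixed-point group by a Glauberman correspondence on pro-$p$-subgroups, and they use the fact that a double cover is invisible on such subgroups. They also suggest that transfer of semisimple characters should shed light on functoriality. Now the Glauberman correspondence is characterised by an identity between a twisted character and an ordinary one \cite{Gl}, a fact already exploited for base change in \cite{BH1}. On a pro-$p$-subgroup, twisted endoscopic transfer is an identity of exactly this shape. So is the relation between the Weil representation and the linear action on Schwartz functions. In both cases the ordinary side is the character of a true representation, so no cancellation can occur, and a semisimple character present on that side must lift. The metaplectic cover plays for us the part of the spin cover in \cite{BB}, and gives access to odd orthogonal groups.

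Section \ref{par1} fixes notation and states the results we quote. Section \ref{par2} is about Galois representations. It shows that the root number of a pair of self-dual parameters with disjoint wild parts does not see their tame parts, except through determinants (proposition \ref{root}).

Section \ref{par3} carries out the two Glauberman arguments. Descending a twisted character to the fixed-point group is also the method of \cite{GV,Oi}; here no Lie algebra is involved, which is why $p$ need not be large. On the way we show that the theta correspondence respects endo-classes (proposition \ref{theta}). This was known for the depth \cite{Pan} and for tame supercuspidal representations \cite{LM}.

The character $\chi$ is treated in section \ref{par4}. The local Gan--Gross--Prasad theorem and proposition \ref{root} express its wild part through the corresponding datum for a smaller group. By induction, the central idempotents it defines have coefficients in $\overline{\mathbb Z}[1/p]$, so it is constant on each endo-parameter. A count of Witt types then shows that distinct endo-parameters are separated.

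\section{Endo-parameters and Langlands parameters}\label{par1}

\subsection{Definitions and notation for classical groups}

Let $F$ be a finite extension of $\mathbb Q_p$, with $p$ odd, and let $E$ be $F$ or a quadratic extension of $F$. A {\it space} is a finite-dimensional $E$-vector space $V$ with a nondegenerate form, hermitian if $E\ne F$, alternating or symmetric if $E=F$. Let $\sigma$ be the involution of $\GL(V)$ taking an element to the inverse of its adjoint. Its fixed points form the isometry group $G^+$ of $V$. We write $G=G(V)$ for $\U(V)$, $\Sp(V)$ or $\SO(V)$. If $V$ is symmetric, $\chi_V$ is the quadratic character attached to its signed discriminant. Quadratic characters are tame, as $p$ is odd.

The double cover $\Mp(V)\to\Sp(V)$ has a unique homomorphic section over each pro-$p$-subgroup. We use it to regard these subgroups as subgroups of $\Mp(V)$. Irreducible representations of $\Mp(V)$ are always genuine.

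Representations are smooth and complex unless stated otherwise. Put $R=\overline{\mathbb Z}[1/p]\subset\CC$. A {\it central idempotent} of $G$ is an idempotent of its complex Bernstein centre. It is {\it integral} if it preserves $C_c^\infty(G,R)$; it then acts functorially on all smooth $R[G]$-modules. When $V$ is symmetric of even dimension, we identify irreducible representations of $G$ that are conjugate under $\Or(V)$, and we only consider $\Or(V)$-invariant central idempotents.

Let $\cW_E$ be the Weil group of $E$ and $\cP$ its wild inertia subgroup, which is also that of $F$. A {\it parameter} is a semisimple representation $M$ of $\cW_E\times\SL_2(\CC)$, and $S_m$ is the $m$-dimensional irreducible representation of $\SL_2(\CC)$. We write $M^\vee$ for the dual. We write $M^*$ for the dual if $E=F$ and for the conjugate dual otherwise. {\it Self-dual of sign $b=\pm1$} means (conjugate) orthogonal or (conjugate) symplectic, as in \cite[\S3]{GGP}.

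An {\it orbit} is a $\cW_E$-orbit $\alpha$ of irreducible representations of $\cP$, identified with the direct sum of its members. The trivial orbit is written $1$. Every parameter decomposes as $M=\bigoplus M_\alpha$, where $M_\alpha|_\cP$ is a multiple of $\alpha$, and we write $M^\alpha$ for the complement of $M_\alpha$. An orbit is {\it self-dual} if $\alpha=\alpha^*$. It is {\it of unitary type} if moreover $E\neq F$ or $\alpha\ne1$. A group of odd order has no nontrivial self-dual irreducible representation. Hence, if $E=F$, orbits of unitary type have even dimension.

For representations of $\cP$, the notation $\rho\approx\rho'$ means that they become isomorphic after deleting their trivial summands.

\subsection{Definitions and notation for semisimple characters}\label{types}

A semisimple stratum $[\Lambda,n,0,\beta]$ in $\End_E(V)$ determines a splitting $V=\bigoplus V^i$, an open pro-$p$-subgroup $\tilde H^1$ of $\GL(V)$ and a set of semisimple characters $\tilde\theta$ of $\tilde H^1$ \cite{S2}. The restrictions of $\tilde\theta$ to the blocks are simple characters with distinct endo-classes $c_i$. The endo-parameter of $\tilde\theta$ is $\sum m_ic_i$, where $m_i\deg c_i=\dim V^i$ \cite[\S12]{KSS}.

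The ramification theorem (\cite{BH2}, \cite[\S6]{BH3}) is a bijection $c\mapsto\alpha_c$ from endo-classes to orbits. It commutes with $*$, matches the trivial objects, and satisfies $\dim\alpha_c=\deg c$. We put $r(\tilde\theta)=\bigoplus m_i\alpha_{c_i}$.

If the stratum is self-dual and $\tilde\theta\circ\sigma=\tilde\theta$, the restriction $\theta$ of $\tilde\theta$ to $H^1=(\tilde H^1)^\sigma\subset G$ is its Glauberman correspondent. These are the {\it semisimple characters of $G$}. The square $\tilde\theta^2$ is a semisimple character for $[\Lambda,n,0,2\beta]$. Squaring permutes the endo-classes, preserving degrees, duality and the trivial class (see \cite[\S7]{BHS}). We put
$$\rho(\theta)=r(\tilde\theta^2).$$
Thus $\rho(\theta)$ and the endo-parameter of $\tilde\theta$ determine each other. We use the following results. They are elementary when $G$ is a torus.

\begin{description}
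\item[(T1)] \cite{BH2,KSS,HKSS} If an irreducible representation of $\GL(V)$ contains $\tilde\theta$, its Langlands parameter restricts to $r(\tilde\theta)$ on $\cP$.

\item[(T2)] \cite[\S12]{KSS} Intertwining in $G^+$ is an equivalence relation on semisimple characters of $G$. Its classes are the {\it endo-parameters of $G$}. The space $V$ and the class of $\theta$ are determined, up to isometry, by the endo-parameter $\sum m_ic_i$ of $\tilde\theta$ together with a Witt type for each self-dual $c_i$. If $E=F$ and $c_i$ is trivial, the Witt type amounts to the isometry class of the block $V^0=\ker\beta$. Otherwise it is the class of a hermitian space of dimension $m_i$ over a quadratic extension, and takes at most two values for given $c_i$ and $m_i$.

\item[(T3)] \cite[\S8]{D}, \cite{HKSS} Every nonzero smooth $R[G]$-module contains a semisimple character. So an irreducible representation $\pi$ has an endo-parameter $\ft(\pi)$. For each endo-parameter $\ft$ there is an integral central idempotent $e_\ft$ acting as $1$ on the $\pi$ with $\ft(\pi)=\ft$ and as $0$ on the others. It is primitive among integral central idempotents.

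\item[(T4)] \cite{HKSS} Let $\pi$ be an irreducible subquotient of the parabolically induced representation $\tau\rtimes\pi_0$, where $\tau$ is an irreducible representation of $\GL_k(E)$ with parameter $\varphi_\tau$ and $\pi_0$ is irreducible. If $\pi$ contains $\theta$ and $\pi_0$ contains $\theta_0$, then $\rho(\theta)=(\varphi_\tau\oplus\varphi_\tau^*)|_\cP\oplus\rho(\theta_0)$.
\end{description}
The square in the definition of $\rho(\theta)$ is the right normalisation for (T4): on a Levi factor $\GL_k(E)$ adapted to the stratum, $\theta$ restricts to the square of the corresponding block of $\tilde\theta$.

\subsection{The Langlands correspondence}\label{llc}

The parameters for $\U(n)$ are self-dual of dimension $n$ and sign $(-1)^{n-1}$. For $\Sp(2n)$ they are orthogonal of dimension $2n+1$ and determinant $1$. For $\SO(2n+1)$ and $\Mp(2n)$ they are symplectic of dimension $2n$. For $\SO(V)$ with $\dim V=2n$ they are orthogonal of dimension $2n$ and determinant $\chi_V$. Let $A_\varphi$ be the component group of the centraliser of $\varphi$ in the dual group.

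Let $V$ run through the spaces of given kind and dimension, and of given discriminant in the symmetric case. We call this a {\it family} of spaces. Once a Whittaker datum is chosen, the correspondence is a bijection $\pi\mapsto(\varphi_\pi,\chi_\pi)$ from the disjoint union of the sets $\mathrm{Irr}\,G(V)$ to the set of pairs formed by a parameter $\varphi$ and a character of $A_\varphi$. The restriction of $\chi_\pi$ to the Galois-fixed centre of the dual group depends only on $V$. See \cite{A,AGIKMS,Mok,KMSW,Moe,Is,CZ}, and \cite[\S\S9--10]{GGP} for this formulation. To an irreducible representation of $\Or(V)$ we attach the data of a constituent of its restriction to $\SO(V)$.

\begin{Definition}
For a self-dual orbit $\alpha$, let $s_\alpha$ act as $-1$ on $(\varphi_\pi)_\alpha$ and as $1$ on its complement. It defines an element of $A_{\varphi_\pi}$, except when $G$ is symplectic and $\alpha=1$; we leave out that orbit in that case. The {\it extended wild parameter} of $\pi$ is
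$$\bx(\pi)=(\rho_\pi,\eta_\pi),\qquad \rho_\pi=\varphi_\pi|_\cP,\qquad\eta_\pi(\alpha)=\chi_\pi(s_\alpha).$$
\end{Definition}

In \cite{KSS} one restricts $\chi_\pi$ to the Galois-fixed part of the centre of the centraliser of $\rho_\pi$. That group is generated by its identity component and the $s_\alpha$, so the two definitions carry the same information.

Fix a nontrivial additive character $\psi_E$ of $E$, trivial on $F$ if $E\neq F$. Root numbers are taken at the centre of symmetry. For self-dual parameters $M$ and $N$ of given signs, of even dimensions if $E=F$, put
$$
\epsilon(M,N)=\begin{cases}\varepsilon(M\otimes N,\psi_E)&\text{if }E\ne F,\\
\varepsilon(M\otimes N,\psi_E)\det M(-1)^{\frac{\dim N}2}\det N(-1)^{\frac{\dim M}2}&\text{if }E=F.\end{cases}
$$
This is a sign, multiplicative for direct sums in each variable \cite[\S\S5--6]{GGP}. We need four properties of the correspondence.

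\begin{description}
\item[(L1)] {\it Cuspidal support} \cite{Moe,Xu,AMS}. In the situation of (T4), we have $\rho_\pi=(\varphi_\tau\oplus\varphi_\tau^*)|_\cP\oplus\rho_{\pi_0}$ and $\eta_\pi=\eta_{\pi_0}$. In particular $\bx$ is constant on Bernstein components.

The assertion on signs is read off from the usual statement. On passing to the cuspidal support, one deletes Jordan blocks in pairs of equal sign or shortens a block without changing its sign, and a block shortened to length zero has sign $1$.

\item[(L2)] {\it Character identities.} Let $V$ be hermitian or alternating, and let $\varphi$ be a bounded parameter for $\U(V)$ or $\Mp(V)$ respectively. Let $\Pi$ be the representation of $\GL(V)$ with parameter $\varphi$, extended to $\GL(V)\rtimes\langle\sigma\rangle$. All characters below are locally integrable functions. There is a constant $c\ne0$ such that, for $u\in G(V)$ with $u^2$ strongly regular and for $v$ equal to $u^2$ (or lying above it in $\Mp(V)$),
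$$\Delta(v)\,D(u\sigma)^{1/2}\,\Theta_\Pi(u\sigma)=c\,D(u^2)^{1/2}\sum_{\varphi_\pi=\varphi}\Theta_\pi(v).$$
Here $D$ is the absolute value of the Weyl discriminant, and $\pi$ runs through irreducible representations of $\U(V)$ or $\Mp(V)$. In the unitary case $\Delta=1$ \cite[Theorem 3.2.1]{Mok}, \cite[Theorem 1.6.1]{KMSW}. In the metaplectic case $\Delta=(\Theta^+-\Theta^-)/|\Theta^+-\Theta^-|$, where $\Theta^\pm$ are the characters of the even and odd Weil representations. This case combines \cite[Theorem 2.2.1]{A} for $\SO(2n+1)$ with the identity of \cite{Luo} for the principal endoscopic datum of \cite{Li}.

\item[(L3)] {\it Theta correspondence.} Let $V$ be symmetric and $W$ alternating. Let $\omega_{V,W}$ be the Weil representation of $\Or(V)\times\Sp(W)$ if $\dim V$ is even, and of $\Or(V)\times\Mp(W)$ if it is odd. Irreducible representations $\pi'$ and $\pi$ {\it correspond} if $\pi'\otimes\pi$ is a quotient of $\omega_{V,W}$.

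(a) \cite{GS} If $\dim V=\dim W+1$, each irreducible representation of $\SO(V)$ has an extension $\pi'$ corresponding to some $\pi$, and $\varphi_\pi$ is a quadratic twist of $\varphi_{\pi'}$.

(b) \cite{AG,CZ} If $\dim V=\dim W+2$ and $\pi'$, $\pi$ correspond, then $\varphi_{\pi'}=\varphi_\pi\chi_V\oplus1$. For compatible Whittaker data, $\chi_{\pi'}$ restricts to $\chi_\pi$.

(c) \cite{Ku}, \cite[Ch.~3]{MVW} Every irreducible representation of either group corresponds to one of the other, far enough up any Witt tower. It continues to do so further up, and at each step the cuspidal support of its partner acquires one tame character of $\GL_1(F)$. If $\dim V$ is odd and $\pi'$ is cuspidal, then $\pi'\otimes\pi$ is a direct summand of $\omega_{V,W}$.

\item[(L4)] {\it The Gan--Gross--Prasad theorem} \cite{W,BP}. Let $V$ be hermitian or symmetric and let $V'\subset V$ be a nondegenerate hyperplane. Let $\pi$, $\pi'$ be irreducible tempered representations of $G(V)$, $G(V')$ with $\Hom_{G(V')}(\pi\otimes\pi',\CC)\ne0$. Then, for normalisations depending only on $V$, $V'$ and $\psi_E$,
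$$\chi_\pi(a)=\epsilon(\varphi_\pi[a],\varphi_{\pi'}),\qquad\chi_{\pi'}(a')=\epsilon(\varphi_\pi,\varphi_{\pi'}[a']),$$
where $\varphi[a]$ is the $(-1)$-eigenspace of a semisimple element $a$ of the centraliser of $\varphi$.
\end{description}

\begin{Lemma}\label{tower}
Suppose that $\dim V$ is even and that $\pi'$ and $\pi$ correspond under $\omega_{V,W}$. Then $\rho_{\pi'}\approx\rho_\pi$, and $\eta_{\pi'}(\alpha)=\eta_\pi(\alpha)$ for every self-dual $\alpha\ne1$.
\end{Lemma}

\begin{proof}
Add hyperbolic planes to one of the two spaces until $\dim V=\dim W+2$, keeping the representation on the other side fixed. By (L3)(c) and (L1), this changes neither the nontrivial part of $\rho$ nor the signs. Now apply (L3)(b), noting that $\chi_V$ is trivial on $\cP$.
\end{proof}

\section{Self-dual parameters and wild inertia}\label{par2}

We determine how much of a self-dual parameter is fixed by its restriction to $\cP$, first for the determinant and then for root numbers.

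\subsection{The component attached to an orbit}\label{component}

Let $\alpha$ be an orbit, $\vartheta$ one of its members and $\cW_T$ the stabiliser of $\vartheta$ in $\cW_E$. Then $\vartheta$ extends to a representation $X$ of $\cW_T$, unique up to a tame character. The parameters restricting to $m\alpha$ are the
\begin{equation}\label{clifford}
M=\Ind_{\cW_T}^{\cW_E}(X\otimes\tau),
\end{equation}
where $\tau$ is a tame parameter over $T$ of dimension $m$ \cite[\S1]{BH3}.

Suppose that $\alpha$ is of unitary type. Choose $s\in\cW_F$ with $\vartheta^s\simeq\vartheta^\vee$, outside $\cW_E$ if $E\ne F$. Then $s\notin\cW_T$, and $\cW_T\cup s\cW_T$ is the Weil group of a field $T_0\supset F$ with $[T:T_0]=2$. For parameters over $T$, the symbol $*$ and the word self-dual refer to $T/T_0$. The quadratic character of $T_0^\times$ attached to $T$ is tame, so it extends to a tame character $\mu_0$ of $T^\times$. This character is self-dual of sign $-1$.

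\begin{Lemma}\label{extension}
If $\alpha$ is of unitary type, $X$ can be chosen self-dual of sign $1$. With this choice, the parameter \eqref{clifford} is self-dual of sign $b$ if and only if $\tau$ is.
\end{Lemma}

\begin{proof}
The dimension of $\vartheta$ is a power of $p$, and the group of tame characters of $T^\times$ is $p$-divisible. So we may twist $X$ to make $\det X$ of finite $p$-power order. Then $X^*=X\otimes\mu$, where $\mu$ is tame of $p$-power order and $\mu^*=\mu^{-1}$. Twisting $X$ by the square root of $\mu$ of $p$-power order makes it self-dual. A further twist by $\mu_0$ corrects the sign if necessary.

A duality of sign $b$ on $M$ is a nondegenerate $\SL_2(\CC)$-invariant bilinear form $B$ such that
$$B(wx,sws^{-1}y)=B(x,y)\quad(w\in\cW_E),\qquad B(x,y)=b\,B(y,s^2x).$$
If $E=F$, one obtains $B$ from the usual invariant form $B_0$ by $B(x,y)=B_0(x,s^{-1}y)$. By Frobenius reciprocity, restriction to the $\vartheta$-isotypic subspace $X\otimes\tau$ is a bijection from such forms to the analogous forms for $\cW_T$. By Schur's lemma, the latter are the tensor products of the form on $X$ with the dualities of sign $b$ on $\tau$.
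\end{proof}

Let $\tau$ and $\tau'$ be tame and self-dual, of the same sign and dimension. Their determinants are self-dual of the same sign \cite[\S3]{GGP}, so
\begin{equation}\label{nu}
\nu=\det\tau/\det\tau'\ \text{ is a tame character of $T^\times$ trivial on $T_0^\times$.}
\end{equation}

\begin{Corollary}\label{det}
Fix a sign $b$.
\begin{enumerate}
\item[(i)] If $\alpha$ is of unitary type and $m\geq1$, some irreducible self-dual parameter of sign $b$ restricts to $m\alpha$.
\item[(ii)] If $E=F$ and $M$ is self-dual of sign $b$ with $M^\cP=0$, then $\det M$ depends only on $M|_\cP$.
\end{enumerate}
\end{Corollary}

\begin{proof}
For (i), take $\tau=S_m$ or $\tau=\mu_0\otimes S_m$. For (ii), a summand $M_\alpha\oplus M_{\alpha^*}$ with $\alpha\ne\alpha^*$ has determinant $1$. For $\alpha$ of unitary type, replacing $\tau'$ by $\tau$ in \eqref{clifford} multiplies the determinant by the restriction of $\nu^{\dim X}$ to $F^\times$. This is trivial by \eqref{nu}.
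\end{proof}

\begin{Remark}\label{normalisation}
When $E=F$, the determinant of $\varphi_\pi$ is fixed by $V$. So for every self-dual $\alpha$, including $\alpha=1$, the determinant of $(\varphi_\pi)_\alpha$ depends only on $V$ and $\rho_\pi$.

A change of normalisation of the correspondence multiplies $\chi_\pi$ by $a\mapsto\det\varphi_\pi[a](z)$ for some $z\in F^\times$ if $E=F$, and by a power of $a\mapsto(-1)^{\dim\varphi_\pi[a]}$ if $E\ne F$ \cite[\S10]{GGP}. Hence the fibres of $\pi\mapsto\bx(\pi)$ do not depend on the normalisation. We may use whichever one (L3) or (L4) requires.
\end{Remark}

\subsection{Root numbers of disjoint parameters}

We use the following case of \cite[Th\'eor\`eme 4.6]{DH}. Let $Y$ be a representation of $\cW_T$ with $Y^\cP=0$ and let $\psi_T$ be a nontrivial additive character of $T$. There is $y\in T^\times$ such that, for every tame representation $\tau$ of $\cW_T$,
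\begin{equation}\label{deligne}
\varepsilon(\tau\otimes Y,\psi_T)=\det\tau(y)\,\varepsilon(Y,\psi_T)^{\dim\tau}.
\end{equation}

\begin{Proposition}\label{root}
Let $M$ and $N$ be self-dual of given signs, and of even dimensions if $E=F$. Suppose that $(M\otimes N)^\cP=0$. Then $\epsilon(M,N)$ depends only on $M|_\cP$, $N|_\cP$ and, if $E=F$, on $\det M$ and $\det N$.
\end{Proposition}

\begin{proof}
By symmetry we may fix $N$ and vary $M$. There are no inertia invariants, so the action of $\SL_2(\CC)$ does not affect the root numbers. By multiplicativity and corollary \ref{det}(ii), it is enough to treat the three cases below. We use the standard identity
\begin{equation}\label{dual}
\varepsilon(Z,\psi)\,\varepsilon(Z^*,\psi)=\begin{cases}1&\text{if conjugation takes $\psi$ to $\psi^{-1}$},\\ \det Z(-1)&\text{if conjugation fixes $\psi$},\end{cases}
\end{equation}
where conjugation may be trivial.

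First let $M=M_\alpha\oplus M_\alpha^*$ with $\alpha\ne\alpha^*$. Then \eqref{dual}, applied to $M_\alpha\otimes N$, gives $\epsilon(M,N)=1$.

Next let $E=F$ and let $M$ be tame and nonzero. Then $N^\cP=0$, and \eqref{deligne} shows that $\epsilon(M,N)$ depends only on $\dim M$ and $\det M$.

Finally let $M=M_\alpha\ne0$ with $\alpha$ of unitary type. Let $M'$ be another choice, and write both in the form \eqref{clifford}, with tame parts $\tau$ and $\tau'$. Put $Y=X\otimes N|_{\cW_T}$ and $\psi_T=\psi_E\circ\tr_{T/E}$. Then $Y^\cP=0$ and $Y^*\simeq Y$. Root numbers are inductive in degree zero, so \eqref{deligne} gives
$$\epsilon(M,N)/\epsilon(M',N)=\nu(y).$$
Let $\bar y$ be the conjugate of $y$ over $T_0$, and let $\mu$ be any tame character of $T^\times$. Compare \eqref{dual} for $Z=\mu\otimes Y$ and for $Z=Y$. If $E\ne F$ we get $\mu(y/\bar y)=1$. If $E=F$ we get $\mu(y/\bar y)=\mu(-1)^{\dim Y}$, which is again $1$ because $\dim N$ is even.

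So $y/\bar y$ is a principal unit. It has a unique square root $u$ among principal units, and $u\bar u=1$. Then $y/u\in T_0^\times$, and $\nu(y)=1$ by \eqref{nu}.
\end{proof}

\section{The Glauberman correspondence and wild inertia}\label{par3}

Let $\theta$ be a semisimple character contained in $\pi$. Our aim is to show that $\rho_\pi\approx\rho(\theta)$. We establish an integral form of Glauberman's character formula (\ref{traces}) and apply it to the Weil representation (\ref{weil}) and to twisted characters (\ref{endoscopy}).

\subsection{Twisted traces on a pro-$p$-group}\label{traces}

Let $\tilde K$ be a second countable pro-$p$-group with a continuous involution $\sigma$, and put $K=\tilde K^\sigma$. Haar measures have total mass $1$.

\begin{Lemma}\label{glauberman}
Let $U$ be an admissible representation of $\tilde K\rtimes\langle\sigma\rangle$ whose character on $\tilde K\sigma$ is an integrable function $\Theta$, invariant under conjugation by $\tilde K$. Let $\tilde\xi$ be a $\sigma$-fixed linear character of $\tilde K$, with eigenspace $U^{\tilde\xi}$. Then
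$$\tr(\sigma\,|\,U^{\tilde\xi})=\int_K\Theta(u\sigma)\,\tilde\xi(u)^{-1}\,du.$$
\end{Lemma}

\begin{proof}
The left side is the integral over $\tilde K$ of $k\mapsto\Theta(k\sigma)\tilde\xi(k)^{-1}$. This function is invariant under $k\mapsto xk\sigma(x)^{-1}$. So it suffices to show that
$$\tilde K\times K\longrightarrow\tilde K,\qquad(x,u)\longmapsto xu\sigma(x)^{-1}$$
takes Haar measure to Haar measure.

We check this in each finite quotient $Q$ of $\tilde K$ by a $\sigma$-stable subgroup. The map $K\to Q^\sigma$ is onto because $p$ is odd. An element $k\sigma$ is uniquely the product of a $p$-element and an involution that commute. By Sylow's theorem the involution is $x\sigma x^{-1}$, with $x\in Q$ unique modulo $Q^\sigma$. The $p$-element is then $xux^{-1}$ with $u\in Q^\sigma$. So every fibre has $|Q^\sigma|$ elements.
\end{proof}

\subsection{The Glauberman correspondence and the Weil representation}\label{weil}

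Let $\WW$ be an alternating space over $F$ and $\psi$ a nontrivial additive character. Let $\omega$ be the Weil representation of $\Mp(\WW)$. The Heisenberg operators satisfy $h(w)h(w')=\psi(\frac12\langle w,w'\rangle)h(w+w')$. Let $\iota$ be the parity operator, given in a Schr\"odinger model by $\iota f(x)=f(-x)$. It commutes with $\omega$.

We recall the classical finite picture \cite{Ho}. Let $L$ be a lattice contained in its $\psi$-dual $L^\perp$, and put $A=L^\perp/L$. The space $\omega^L$ of vectors fixed by $h(L)$ has dimension $|A|^{1/2}$. The $h(w)$, $w\in A$, form a basis of $\End(\omega^L)$. On $\omega^L$ we have
\begin{equation}\label{parity}
\iota=|A|^{-1/2}\sum_{w\in A}h(w),\qquad\tr\iota=1.
\end{equation}
As $L$ shrinks, the $\omega^L$ exhaust $\omega$. The next lemma is essentially known (compare \cite{Li}); we give a proof in the form we need.

\begin{Lemma}\label{one}
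Let $K$ be a pro-$p$-subgroup of $\Sp(\WW)$ stabilising $L$. Then $\tr(\iota\,\omega(u)\,|\,\omega^L)=1$ for all $u\in K$. In particular $\Theta^+-\Theta^-=1$ on every open pro-$p$-subgroup.
\end{Lemma}

\begin{proof}
Call this trace $\lambda(u)$. As $p$ is odd, $-u$ has no nonzero fixed point on any finite abelian $p$-group on which $K$ acts.

Let $L'\subset L$ be a $u$-stable lattice. Then $\iota\omega(u)$ permutes the nontrivial $L$-eigenspaces in $\omega^{L'}$ without fixing any. So $\lambda(u)$ does not depend on $L$, and hence depends only on the conjugacy class of $u$ in $\Sp(\WW)$. We may therefore assume that $K$ is the pro-$p$-radical of an Iwahori subgroup.

The number $|\lambda(u)|^2$ is the trace of conjugation by $\iota\omega(u)$ on $\End(\omega^L)$. This is the number of fixed points of $-u$ in $A$, namely $1$. Thus $\lambda$ is a virtual character of $K$ of norm $1$ with $\lambda(1)=1$, so it is a linear character. The group $K$ is generated by elements of root subgroups, and each of these has conjugates arbitrarily close to $1$. Hence $\lambda=1$.
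\end{proof}

\begin{Proposition}\label{theta}
Let $V$ be symmetric and $W$ alternating, of any dimensions. Let $\theta'$ and $\theta$ be semisimple characters of $\SO(V)$ and $\Sp(W)$. If $\omega_{V,W}$ contains $\theta'\otimes\theta$, then $\rho(\theta')\approx\rho(\theta)$.
\end{Proposition}

\begin{proof}
Put $\WW=V\otimes W$. Let $\tilde K\subset\GL(V)\times\GL(W)$ be the group carrying $\tilde\xi=\tilde\theta'\otimes\tilde\theta$. It acts linearly on $\WW$, with $\langle kw,\sigma(k)w'\rangle=\langle w,w'\rangle$.

The representation $\omega_{V,W}$ is the pull-back of $\omega$ by a splitting into the extension of $\Sp(\WW)$ by the eighth roots of unity. On the pro-$p$-group $K=\tilde K^\sigma$ such a splitting is unique, so it is the one used in lemma \ref{one}. Choose a $\tilde K$-stable lattice $L\subset L^\perp$ such that $\omega^L$ contains $\theta'\otimes\theta$. Then $L^\perp$ is also $\tilde K$-stable.

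Consider the permutation representation $U=\CC[A]$ of $\tilde K$, and the operator
$$\mathcal F\delta_w=|A|^{-1/2}\sum_{w'\in A}\psi(\tfrac12\langle w,w'\rangle)\,\delta_{w'}.$$
It satisfies $\mathcal F^2=1$ and $\mathcal Fk=\sigma(k)\mathcal F$. We let $\sigma$ act on $U$ by $\mathcal F$. Identify $U$ with $\End(\omega^L)$ by $\delta_w\mapsto h(w)$. Then $u\in K$ acts by conjugation by $\omega(u)$, and \eqref{parity} shows that $\mathcal F$ is right multiplication by $\iota$. By lemma \ref{one},
$$\tr(u\sigma\,|\,U)=\tr(\omega(u)\,|\,\omega^L)\;\tr(\iota\,\omega(u)^{-1}\,|\,\omega^L)=\tr(\omega(u)\,|\,\omega^L).$$
By lemma \ref{glauberman}, the trace of $\sigma$ on $U^{\tilde\xi}$ is the multiplicity of $\theta'\otimes\theta$ in $\omega^L$. Hence $U^{\tilde\xi}\ne0$.

This means that $\tilde\xi$ is trivial on the stabiliser of a point of $A$. The same is then true of $\tilde\xi^2$, which therefore occurs in $U\subset C_c^\infty(V\otimes W)$. So it occurs in an irreducible subquotient $\Pi'\otimes\Pi$ of this representation of $\GL(V)\times\GL(W)$.

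Filter $C_c^\infty(V\otimes W)$ by the rank of tensors. Up to unramified twists, the piece of rank $k$ is parabolically induced from $C_c^\infty(\GL_k(F))$, with the other two Levi factors acting trivially. Here $\GL_k\times\GL_k$ acts through $m\mapsto g'm\,{}^tg$, so only Bernstein components of the form $(\mathfrak s,\mathfrak s)$ occur. Hence the inertial supports of $\Pi'$ and $\Pi$ agree apart from unramified characters of $\GL_1(F)$. By (T1), $r(\tilde\theta'^2)\approx r(\tilde\theta^2)$.
\end{proof}

Statement (T3) does not cover metaplectic groups. Reduction modulo $2$ supplies what we need.

\begin{Lemma}\label{mod2}
Let $\dim V$ be odd. Every nonzero $\Mp(W)$-subrepresentation $U$ of $\omega_{V,W}$ contains a semisimple character of $\Sp(W)$.
\end{Lemma}

\begin{proof}
Realise $\omega_{V,W}$ in a Schr\"odinger model $C_c^\infty(Y,\CC)$. The formulas for the action involve only roots of unity and powers of $p^{1/2}$, so they preserve $C_c^\infty(Y,R)$.

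Let $\mathfrak O$ be a valuation ring of $\CC$ whose residue field $\kappa$ has characteristic $2$. It contains $R$. A nonzero element of $U$ takes finitely many values, so a multiple of it is $\mathfrak O$-valued with nonzero reduction. The image of $U\cap C_c^\infty(Y,\mathfrak O)$ in $C_c^\infty(Y,\kappa)$ is thus a nonzero smooth $R[\Mp(W)]$-module.

The kernel $\{\pm1\}$ of the cover acts trivially on this module, so it is an $R[\Sp(W)]$-module. By (T3), the idempotent of some semisimple character $\theta$ acts on it nontrivially. That idempotent has coefficients in $R$, so it is nonzero on $U$.
\end{proof}

\subsection{The Glauberman correspondence and twisted endoscopy}\label{endoscopy}

\begin{Proposition}\label{lift}
Let $\pi$ be an irreducible representation of $\U(V)$ or $\Mp(V)$ with bounded parameter $\varphi$. If $\pi$ contains a semisimple character $\theta$ of $G(V)$, then $\varphi|_\cP=\rho(\theta)$.
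\end{Proposition}

\begin{proof}
We use the notation of (L2). Let $u\in H^1$. The eigenvalues of $1+\Ad(u)$ are units, because $p$ is odd. On the $(-1)$-eigenspace of $\sigma$ in $\End_E(V)$, the operator $1-\Ad(u\sigma)$ is $1+\Ad(u)$. So $D(u\sigma)=D(u)=D(u^2)$. Also $\Delta(u^2)=1$ by lemma \ref{one}. Therefore
$$\Theta_\Pi(u\sigma)=c\sum_{\varphi_{\pi_1}=\varphi}\Theta_{\pi_1}(u^2)\qquad\text{for almost all }u\in H^1.$$
Apply lemma \ref{glauberman} to $\tilde K=\tilde H^1$ and $\tilde\xi=\tilde\theta^2$. We have $\tilde\xi(u)=\theta(u^2)$, and $u\mapsto u^2$ is a measure-preserving bijection of $H^1$. We obtain
$$\tr\bigl(\sigma\,|\,\Pi^{\tilde\theta^2}\bigr)=c\sum_{\varphi_{\pi_1}=\varphi}\dim\pi_1^{\theta}.$$
The terms of the sum are nonnegative, and the term for $\pi$ is positive. So $\Pi$ contains $\tilde\theta^2$, and (T1) applies.
\end{proof}

\begin{Theorem}\label{ramification}
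Let $G$ be a unitary, symplectic or special orthogonal group. If an irreducible representation $\pi$ of $G$ contains the semisimple character $\theta$, then $\rho_\pi\approx\rho(\theta)$.
\end{Theorem}

The dimensions of both sides are fixed by $V$, so each side determines the other.

\begin{proof}
We leave the even orthogonal groups to the end. For the other groups, (T4) and (L1) allow us to assume that $\pi$ is cuspidal. Its parameter is then bounded.

For unitary groups the assertion is proposition \ref{lift}. For symplectic groups it is the ramification theorem of \cite[\S7]{BHS}. That theorem says that the transfer of a cuspidal $\pi$ to $\GL_{2n+1}(F)$ has the endo-parameter of $\tilde\theta^2$, with one trivial class added.

Let $G=\SO(V)$ with $\dim V$ odd, and take $W$ alternating of dimension $\dim V-1$. By (L3)(a), an extension of $\pi$ corresponds to a representation $\pi_W$ of $\Mp(W)$, whose parameter is bounded and restricts to $\rho_\pi$ on $\cP$. By (L3)(c), $\pi_W$ embeds in $\omega_{V,W}$. By lemma \ref{mod2} it contains a semisimple character $\theta_W$. Then $\omega_{V,W}$ contains $\theta\otimes\theta_W$. Propositions \ref{lift} and \ref{theta} give $\rho_\pi=\rho(\theta_W)\approx\rho(\theta)$.

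Finally let $G=\SO(V)$ with $\dim V$ even. An irreducible representation of $\Or(V)$ containing $\pi$ corresponds to a representation $\pi_W$ of some $\Sp(W)$. By (T3), $\pi_W$ contains a semisimple character $\theta_W$. Lemma \ref{tower}, the symplectic case and proposition \ref{theta} give in turn
$$\rho_\pi\approx\rho_{\pi_W}\approx\rho(\theta_W)\approx\rho(\theta).\qedhere$$
\end{proof}

\section{The wild Langlands correspondence}\label{par4}

By (L1), for each extended wild parameter $\bx=(\rho,\eta)$ there is a central idempotent $e_\bx$ of $G$ that cuts out the $\pi$ with $\bx(\pi)=\bx$. Define $e_\rho$ likewise. By theorem \ref{ramification}, $e_\rho$ is a sum of idempotents $e_\ft$, so it is integral. We prove that $e_\bx$ is integral too (\ref{integrality}), and then that it equals a single $e_\ft$ (\ref{count}).

\subsection{Integrality of the idempotents}\label{integrality}

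We use a standard consequence of direct integral decomposition \cite[\S1]{Be}. Let $U$ be a nonzero smooth unitarisable representation of a reductive $p$-adic group, of countable dimension. Then $U$ has an irreducible quotient. If the completion of $U$ is weakly contained in the regular representation, the quotient can be chosen tempered.

Let $V$ be hermitian or symmetric, let $V'$ be a nondegenerate hyperplane, and put $G'=G(V')$. Say that $\bx$ and $\bx'$ are {\it linked} if they are the extended wild parameters of irreducible tempered representations $\pi$ of $G$ and $\pi'$ of $G'$ with $\Hom_{G'}(\pi\otimes\pi',\CC)\ne0$.

\begin{Lemma}\label{linked}
Given $\rho$ and $\bx'$, at most one extended wild parameter of the form $(\rho,\eta)$ is linked to $\bx'$.
\end{Lemma}

\begin{proof}
Let $M$ and $N$ be the parameters of $\pi$ and $\pi'$, and let $\alpha$ be a self-dual orbit. The orbit $\gamma=\alpha^\vee$ is also self-dual. By (L4),
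$$\eta_\pi(\alpha)=\epsilon(M_\alpha,N_\gamma)\,\epsilon(M_\alpha,N^\gamma),\qquad
\eta_{\pi'}(\gamma)=\epsilon(M_\alpha,N_\gamma)\,\epsilon(M^\alpha,N_\gamma).$$
The common factor cancels, and we get
$$\eta_\pi(\alpha)=\eta_{\pi'}(\gamma)\,\epsilon(M_\alpha,N^\gamma)\,\epsilon(M^\alpha,N_\gamma).$$
Neither $M_\alpha\otimes N^\gamma$ nor $M^\alpha\otimes N_\gamma$ has $\cP$-invariants. By proposition \ref{root} and remark \ref{normalisation}, the right side depends only on $\rho$, $\bx'$, $V$ and $V'$.
\end{proof}

\begin{Proposition}\label{integral}
For every $G$ and every $\bx$, the idempotent $e_\bx$ is integral.
\end{Proposition}

\begin{proof}
{\it Unitary and orthogonal groups.} We argue by induction on $\dim V$. Suppose that $\dim V\le1$, or that $V$ is symmetric of dimension $2$. A self-dual orbit occurring in a parameter then fills it. So $s_\alpha$ is central, its sign depends only on $V$, and $e_\bx=e_\rho$.

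Otherwise choose $V'$ as above. Let $\check e_{\bx'}$ be the image of $e_{\bx'}$ under $g\mapsto g^{-1}$. It cuts out the contragredients of the $\pi'$ with $\bx(\pi')=\bx'$, and it is integral by induction. We claim that, on every irreducible tempered representation $\pi$ of $G$,
\begin{equation}\label{key}
e_\bx=\sum_{\bx'\text{ linked to }\bx}\check e_{\bx'}\,e_\rho .
\end{equation}
The $\check e_{\bx'}$ act through restriction to $G'$, and the sum is finite on each vector.

Both sides vanish if $\rho_\pi\ne\rho$, so suppose that $\rho_\pi=\rho$. We have $\pi=\bigoplus_{\bx'}\check e_{\bx'}\pi$. The restriction of $\pi$ to $G'$ is weakly contained in the regular representation. So each nonzero summand has an irreducible tempered quotient, which shows that its index $\bx'$ is linked to $\bx(\pi)$. If $\bx(\pi)=\bx$, the right side of \eqref{key} is therefore the identity. If $\bx(\pi)\ne\bx$, it is zero by lemma \ref{linked}. This proves the claim.

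Now let $f\in C_c^\infty(G,R)$, and apply both sides of \eqref{key} to $f$ in the left regular representation. For $v$ in a tempered $\pi$, the map $f\mapsto\pi(f)v$ is $G$-equivariant. So the two resulting functions act in the same way on every irreducible tempered representation, and they are equal by the Plancherel theorem. The right side is $R$-valued, because $e_\rho$ and the $\check e_{\bx'}$ are integral. Hence so is $e_\bx f$.

\smallskip
{\it Symplectic groups.} Let $G=\Sp(W)$ with $\dim W=2n$, and let $V$ be the split symmetric space of dimension $4n$. A polarisation of $V$ realises $\omega_{V,W}$ on $C_c^\infty(W^{2n},\CC)$, with $G$ acting through its natural action on $W^{2n}$. Both $G$ and $\Or(V)$ preserve $C_c^\infty(W^{2n},R)$.

Let $\bx'$ be an extended wild parameter for $\SO(V)$. If $e_{\bx'}e_\bx\,\omega_{V,W}\ne0$, this unitarisable representation of $\Or(V)\times G$ has an irreducible quotient. That quotient is also one of $\omega_{V,W}$, so lemma \ref{tower} shows that $\bx'$ determines $\bx$. Hence $e_\bx$ acts on $\omega_{V,W}$ as a sum of idempotents $e_{\bx'}$. These are integral by the first part, so $e_\bx$ preserves $C_c^\infty(W^{2n},R)$.

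The orbit of a basis of $W$ is closed in $W^{2n}$, and $G$ acts freely on it. Restriction to this orbit is $G$-equivariant and maps $C_c^\infty(W^{2n},R)$ onto $C_c^\infty(G,R)$. So $e_\bx$ is integral.
\end{proof}

\subsection{Endo-parameters and extended wild parameters}\label{count}

\begin{Theorem}\label{main}
Let $F$ be a finite extension of $\mathbb Q_p$, $p$ odd, and let $G$ be a unitary, symplectic or special orthogonal group over $F$. For irreducible representations $\pi_1$ and $\pi_2$ of $G$,
$$\ft(\pi_1)=\ft(\pi_2)\iff\bx(\pi_1)=\bx(\pi_2).$$
Thus there is a unique bijection from the endo-parameters of $G$ to its extended wild parameters that is compatible with the local Langlands correspondence. For $G=\SO(2n)$, both sets are taken up to conjugation by the full orthogonal group.
\end{Theorem}

\begin{proof}
By proposition \ref{integral}, $e_\bx e_\ft$ is an integral central idempotent. By (T3) it is $0$ or $e_\ft$. So $\bx(\pi)$ depends only on $\ft(\pi)$. Every endo-parameter is of the form $\ft(\pi)$: take an irreducible quotient of the representation compactly induced from $\theta$. We therefore have a surjection $\ft\mapsto\bx(\ft)$, and we must show that it is injective.

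Let $V$ run through its family. Fix $\rho$, and let $\cT$ be the set of pairs $(V,\ft)$ for which $\bx(\ft)$ has first component $\rho$. Assume that $\cT$ is not empty. It suffices to show that the second component $\eta$ takes at least $|\cT|$ values on $\cT$. Let $r$ be the number of orbits of unitary type in $\rho$.

\smallskip
{\it An upper bound for $|\cT|$.} By theorem \ref{ramification}, the endo-parameter of $\tilde\theta$ is the same for all elements of $\cT$. By (T2), there are at most $2^r$ choices for the Witt types at the classes of unitary type. In the unitary case there are no other choices. In the symplectic case $V^0$ is determined by its dimension. In these two cases put $d=0$.

In the orthogonal case write $V=V^0\perp V^1$, and let $\rho^1$ be $\rho$ without its trivial summands. The restriction of $\tilde\theta$ to $\GL(V^1)$ is a $\sigma$-fixed semisimple character. Choose an irreducible representation of the even orthogonal group $\SO(V^1)$ containing its Glauberman correspondent. Its parameter has determinant $\chi_{V^1}$ and, by theorem \ref{ramification}, restricts to $\rho^1$. By corollary \ref{det}(ii),
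\begin{equation}\label{disc}
\text{every orthogonal parameter restricting to $\rho^1$ has determinant $\chi_{V^1}$.}
\end{equation}
So $\chi_{V^0}=\chi_V\chi_{V^1}$ and $m=\dim V^0$ are the same for all elements of $\cT$. There are two symmetric spaces with these invariants if $m\ge3$, or if $m=2$ and $\chi_{V^0}\ne1$; we then put $d=1$. Otherwise there is only one, and we put $d=0$. In all cases
$$|\cT|\le2^{r+d}.$$

{\it A lower bound for the number of values of $\eta$.} We construct a parameter $\varphi$ for the family with $\varphi|_\cP=\rho$. For each $\alpha$ of unitary type in $\rho$, take $\varphi_\alpha$ irreducible and self-dual of the required sign, by corollary \ref{det}(i). For each pair $\alpha\ne\alpha^*$, take any $\varphi_\alpha$ with the required restriction and put $\varphi_{\alpha^*}=\varphi_\alpha^*$. If $E=F$, it remains to choose the tame part $\varphi_1$.
\begin{itemize}
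\item For a symplectic group, its dimension $l$ is odd. Take $\varphi_1=\mu\otimes S_l$, where $\mu$ is the quadratic character that makes $\det\varphi$ trivial.
\item For an odd orthogonal group, take $\varphi_1=S_{m-1}$, which is zero if $m=1$.
\item For an even orthogonal group, take $\varphi_1=S_{m-1}\oplus\chi_{V^0}$ if $m>0$, and $\varphi_1=0$ if $m=0$. Then $\det\varphi=\chi_V$ by \eqref{disc}.
\end{itemize}

Consider the $r$ orbits of unitary type, together with the trivial orbit if $d=1$. For each of them, $\varphi_\alpha$ has an irreducible summand of multiplicity one that is self-dual of the same sign as $\varphi$. The identity component of the centraliser of $\varphi$ acts trivially on such a summand. So these $r+d$ elements $s_\alpha$ are linearly independent in the $\mathbb F_2$-vector space $A_\varphi$.

Every character of $A_\varphi$ is $\chi_\pi$ for some $\pi$ with parameter $\varphi$, on some group of the family. Hence $\eta$ takes at least $2^{r+d}$ values on $\cT$, as required.
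\end{proof}

By (T3), the theorem also says that the blocks of smooth representations of $G$ over $\overline{\mathbb Z}[1/p]$ are indexed by the extended wild parameters, with the same convention for $\SO(2n)$. We end with a consequence of theorem \ref{ramification}. The depth of a parameter is its highest break in the upper numbering for $F$.

\begin{Corollary}\label{depth}
For every odd $p$, each irreducible representation $\pi$ of $G$ has the same depth as $\varphi_\pi$.
\end{Corollary}

\begin{proof}
Let $\pi$ contain $\theta$, attached to $[\Lambda,n,0,\beta]$. If $\beta=0$, both depths are zero. Otherwise let $e$ be the period of $\Lambda$ over $F$. The stratum $[\Lambda,n,n-1,\beta]$ is fundamental, and lattice filtrations are Moy--Prasad filtrations \cite{Le}. So $\pi$ contains an unrefined minimal $K$-type of depth $n/e$, and has that depth \cite{MP}.

For the same reason, an irreducible representation of $\GL(V)$ containing $\tilde\theta^2$ has depth $n/e$, with the valuation normalised on $F$. Its parameter has the same depth, by \cite{ABPS} and because $E/F$ is tame. That parameter restricts to $\rho(\theta)\approx\rho_\pi$ on $\cP$.
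\end{proof}

\end{document}
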